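\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumitem}
\newlist{enuma}{enumerate}{1}
\setlist[enuma]{label=\rm(\alph*),itemsep=4pt,leftmargin=*}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Hyp}[Thm]{Hypotheses}
\newtheorem{Th}{Theorem}
\renewcommand{\theTh}{\Alph{Th}}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Lo}{\otimes^{\mathbb{L}}}
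\newcommand{\nsg}{\trianglelefteq}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Syl}{Syl}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\len}{len}

\title{Puig's finiteness conjecture for principal blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for each finite $p$-group $S$, only finitely many interior $S$-algebras occur as source algebras of principal $p$-blocks of finite groups with Sylow subgroup $S$. Thus the groups which realize a given fusion system fall into finitely many classes under splendid Morita equivalence of their principal blocks, and Donovan's conjecture holds for principal blocks. The main step is a bound, independent of the field of definition, for the composition lengths of indecomposable $p$-permutation modules in the principal blocks of finite reductive groups in characteristic different from $p$. These groups need not be connected, and there is no restriction on $p$.
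\end{abstract}

\maketitle

Fix a prime $p$, and set $k=\overline{\F}_p$. Let $G$ be a finite group with $S\in\Syl_p(G)$, and let $(kG)^S$ be the algebra of elements fixed under conjugation by $S$. Up to conjugacy, $(kG)^S$ has a unique primitive idempotent $i$ of augmentation $1$. The algebra
\[ A(G)=i\,kG\,i, \]
together with the homomorphism $s\mapsto si$ from $S$ to $A(G)^\times$, is the \emph{source algebra} of the principal block of $G$. It is Morita equivalent to that block. It also determines the fusion system $\mathcal{F}_S(G)$, and the vertices and sources of the modules in the block. Two such source algebras are isomorphic as interior $S$-algebras, for suitable identifications of the Sylow subgroups with $S$, exactly when the blocks are \emph{splendidly} Morita equivalent, i.e., equivalent via a $p$-permutation bimodule. We refer to \cite{Th} and \cite[Volume II]{Li} for these facts.

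A fusion system can be realized by infinitely many simple groups. For example, Broto, M\o{}ller, and Oliver showed that the $p$-fusion system of a Chevalley group $\mathbb{G}(q)$, for $q$ prime to $p$, depends only on the closed subgroup of $\Z_p^\times$ generated by $q$ \cite[Theorem A]{BMO1}. In \cite{BMO2} they used this freedom to choose realizations which have all of the automorphisms of the fusion system. Their results compare these groups $p$-locally, and it is natural to ask how much the modular representation theory can vary within such a family. Puig's finiteness conjecture predicts that it varies very little: only finitely many source algebras should occur among all blocks with a given defect group (see \cite[\S\,38]{Th}). Donovan's conjecture is the weaker statement that there are only finitely many Morita equivalence classes.

Our main result is that Puig's conjecture holds for principal blocks. Let $\cO$ be the ring of Witt vectors of $k$.

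\begin{Th}\label{ThA}
Let $S$ be a finite $p$-group. As $G$ ranges over all finite groups with Sylow $p$-subgroup $S$, the dimension of $A(G)$ is bounded. Up to isomorphism of interior $S$-algebras, only finitely many source algebras occur for the principal blocks of the $kG$, and likewise for those of the $\cO G$.
\end{Th}

\begin{proof}
By Proposition \ref{p:all}, there is an idempotent $j\in(kG)^S$ of augmentation $1$ such that the composition length of $kGj$ is bounded in terms of $|S|$. We can choose $i$ so that $kGi$ is a summand of $kGj$. Then $\dim A(G)=\dim\End_{kG}(kGi)$ is at most the square of that bound.

Now let $i_0$ be a primitive idempotent of $(\F_pG)^S$ of augmentation $1$. The local ring $i_0(\F_pG)^Si_0$ has residue field $\F_p$, so $i_0$ remains primitive over $k$. Thus $A(G)$ is obtained by extension of scalars from an interior $S$-algebra over $\F_p$ of bounded dimension, and there are only finitely many of these. Finally, a source algebra over $\cO$ is determined by its reduction modulo $p$ \cite[Lemma 7.8]{Pu-nil}.
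\end{proof}

In particular, the finite groups which realize a given fusion system have only finitely many principal blocks up to splendid Morita equivalence. We also record the following consequences.

\begin{Th}\label{ThB}
Let $S$ be a finite $p$-group. Consider the principal $p$-blocks of all finite groups with Sylow $p$-subgroup $S$.
\begin{enuma}
\item They fall into finitely many Morita equivalence classes, over $k$ and over $\cO$. In particular, their Cartan invariants and decomposition numbers are bounded.
\item Their indecomposable $p$-permutation modules have bounded composition length.
\item Only finitely many modules for subgroups of $S$ occur as sources of their simple modules.
\end{enuma}
\end{Th}

\begin{proof}
Point (a) is immediate from Theorem \ref{ThA}. Each module $M$ in the block is a summand of $kGi\otimes_{kS}iM$. If $M$ is an indecomposable $p$-permutation module, then $iM$ is a permutation $kS$-module, so $M$ is a summand of $kGi\otimes_{kQ}k$ for some $Q\le S$. This is a quotient of $kGi$, which proves (b). If $M$ is simple, then it has a source which is a summand of a restriction of the simple $A(G)$-module $iM$. So (c) follows from Theorem \ref{ThA}.
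\end{proof}

Theorems \ref{ThA} and \ref{ThB} depend on the classification of finite simple groups, which is used only in Section \ref{s:red}. They are deduced from the next theorem, whose proof does not use the classification. By a \emph{Steinberg endomorphism} of a connected reductive group we always mean an endomorphism some power of which is a Frobenius endomorphism.

\begin{Th}\label{ThC}
Let $\bH$ be a linear algebraic group over $\overline{\F}_{q_0}$, for a prime $q_0\ne p$, whose identity component $\bG$ is reductive. Let $F$ be an endomorphism of $\bH$ which restricts to a Steinberg endomorphism of $\bG$. Let $M$ be an indecomposable $p$-permutation $k\bH^F$-module whose restriction to $\bG^F$ lies in the principal block. Then the composition length of $M$ is bounded by a function of $p$, $\dim\bG$, $|\bH/\bG|$, and $|\bH^F|_p$.
\end{Th}

\begin{proof}
We can replace $\bH$ by $\bH^F\bG$. The theorem is then the case $P_0=1$ of Proposition \ref{p:main}.
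\end{proof}

Puig's conjecture was previously known for certain defect groups and for certain families of groups. These include cyclic defect groups \cite{Li-cyc}, Klein four defect groups \cite{CEKL}, principal $2$-blocks with dihedral defect groups \cite{KL}, and the symmetric groups \cite{Pu-sym}. Puig also determined the source algebra of the principal block of $\mathbb{G}(q)$ when $p$ divides $q-1$ but not the order of the Weyl group \cite{Pu-Chev}. For Donovan's conjecture, see for example the reduction theorem of D\"uvel \cite{Du}, the work of Hiss and Kessar on classical groups \cite{HK}, and the theorem of Eaton and Livesey for abelian $2$-groups \cite{EL}.

The closest earlier result we know is that of Eteve \cite{Et}. Using categorical traces, he shows that up to Morita equivalence, the unipotent blocks in characteristic $p$ of a connected reductive group depend on $q\in\Z_p^\times$ in a locally constant way. So we do not regard the bound on Cartan invariants in Proposition \ref{p:Cartan} as new. We prove it directly, since we need a bound on cohomology which comes out of the same induction. What is new here is the bound for modules with arbitrary vertex. It is this which controls the source algebra, and which allows us to pass from simple groups to all finite groups.

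The proof of Theorem \ref{ThC} rests on Rickard's complexes of $p$-permutation modules \cite{Ri}, and on a theorem of Bonnaf\'e and Rouquier \cite{BR}: at its first appearance in the complex of a Deligne--Lusztig variety, a projective module occurs in only one degree. The fixed point sets of Deligne--Lusztig varieties were studied by Bonnaf\'e, Dat, and Rouquier \cite{BDR}. These varieties cannot suffice for our purpose, because their $p$-stabilizers lie in tori. For each $p$-subgroup $Q$ we therefore construct a variety with three properties:
\begin{itemize}
\item its stabilizers have order at most $|Q|$;
\item its $Q$-fixed point set is made out of Deligne--Lusztig varieties for the centralizer of $Q$; and
\item the part of its cohomology in the principal block has bounded length.
\end{itemize}
A module with vertex $Q$ then first appears in just one degree of the complex of such a variety, and its length is bounded in terms of the cohomology and of modules already treated.

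We prove nothing about non-principal blocks. Nor do we show that the equivalences of fusion systems in \cite{BMO1} lift to equivalences of blocks, but only that each such family of groups gives finitely many classes of principal blocks.

Two lemmas on minimal complexes are proven in Section \ref{s:perm}, and the results we need about reductive groups are collected in Section \ref{s:back}. We then treat projective modules in Section \ref{s:proj}, modules with arbitrary vertex in Section \ref{s:vertex}, and arbitrary finite groups in Section \ref{s:red}.

\smallskip
\textbf{Notation:} Modules are finitely generated left modules, and complexes are bounded unless they are derived tensor products. We write $\len(M)$ for the composition length of $M$, $[M:V]$ for the multiplicity in $M$ of a simple module $V$, and $\Pi_V$ for the projective cover of $V$. The principal block idempotent of $kG$ is $b_0(G)$. When $N\nsg G$, the length of a $kG$-module over $N$ lies between its length over $G$ and $|G/N|$ times that length. All bounds are allowed to depend on $p$.

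\section{Complexes of $p$-permutation modules}\label{s:perm}

Let $\Gamma$ be a finite group. A \emph{$p$-permutation module} is a direct summand of a permutation $k\Gamma$-module. For such a module $M$ and a $p$-subgroup $P\le\Gamma$, let $M(P)$ be the Brauer quotient, a $p$-permutation $k[N_\Gamma(P)/P]$-module. We use the following facts, where (B1) and (B2) are in \cite{Br} and (B3) is a case of the Burry--Carlson--Puig theorem \cite{BC}.
\begin{enumerate}[label=\rm(B\arabic*),itemsep=4pt,leftmargin=*]
\item If $P\nsg P'$, then $M(P)(P'/P)\cong M(P')$. If $e$ is a central idempotent, then $(eM)(P)=\Br_P(e)M(P)$.
\item If $M$ is indecomposable, then $M(P)\ne0$ if and only if $P$ is contained in a vertex of $M$. Also, $M\mapsto M(P)$ is a bijection, on isomorphism classes, from the indecomposable $p$-permutation modules with vertex $P$ to the indecomposable projective $k[N_\Gamma(P)/P]$-modules.
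\item If $M$ is indecomposable and $P$ is not a vertex of $M$, then $M(P)$ has no nonzero projective summand.
\end{enumerate}

A complex is \emph{minimal} if it has no nonzero contractible summand. Equivalently, no component of the differential between indecomposable summands is an isomorphism. Each complex is the sum of a contractible complex and a minimal one, its \emph{minimal model}. If $C$ is a minimal complex of projective modules, then $\Pi_V$ occurs in $C^n$ if and only if $\Hom(C,V[-n])\ne0$ in the derived category.

The first lemma is standard; compare \cite{Bo}.

\begin{Lem}\label{l:count}
Let $C$ be a minimal complex of $p$-permutation $k\Gamma$-modules, and let $M$ be an indecomposable $p$-permutation module with vertex $P$. Then the multiplicity of $M$ in $C^n$ equals that of $M(P)$ in degree $n$ of the minimal model of $C(P)$.
\end{Lem}

\begin{proof}
By (B2) and (B3), the first multiplicity is that of $M(P)$ in $C^n(P)$. So it suffices to show that $C(P)$ has no nonzero contractible summand with projective terms. If it had one, then by the Krull--Schmidt theorem some component $\phi\colon M'\to M''$ of the differential of $C$, between indecomposable summands with vertex $P$, would induce an isomorphism $M'(P)\cong M''(P)$. Then $M'\cong M''$, and $\phi$, regarded as an endomorphism, is not nilpotent. So $\phi$ is an isomorphism, contradicting minimality.
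\end{proof}

\begin{Lem}\label{l:minimal}
Let $C$ be a minimal complex of $k\Gamma$-modules, and write $C^n=\Pi^n\oplus M^n$ with $\Pi^n$ projective.
\begin{enuma}
\item For each simple module $V$ and for either choice of sign, the multiplicity of $\Pi_V$ in $\Pi^n$ is at most $[H^n(C):V]+[C^{n\pm1}:V]$.
\item Fix $c\ge1$ and $n_0$ with $|n_0|\le c$. Assume that $H^n(C)$ and $M^n$ vanish for $|n|>c$. Assume that the $H^n(C)$, the indecomposable summands of the $\Pi^n$, and the $M^n$ for $n\ne n_0$ all have length at most $c$. Then $C^n=0$ for $|n|>c$, and the length of $\bigoplus_nC^n$ is bounded in terms of $c$.
\end{enuma}
\end{Lem}

\begin{proof}
\textbf{(a)} Let $B^n\le Z^n\le C^n$ be the boundaries and the cycles. A surjection onto a projective module splits, so by minimality the projection of $B^n$ to $\Pi^n$ lies in the radical. Hence the head of $\Pi^n$ is a quotient of $C^n/B^n$, which is an extension of a submodule of $C^{n+1}$ by $H^n(C)$. Dually, since projective modules are injective, the socle of $\Pi^n$ lies in $Z^n$, which is an extension of $H^n(C)$ by a quotient of $C^{n-1}$.

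\smallskip\noindent\textbf{(b)} The vanishing follows by applying (a) to the highest and lowest nonzero terms. Also by (a),
\[ \len(C^n)\le c+c\bigl(c+\len(C^{n\pm1})\bigr)\qquad\text{for } n\ne n_0. \]
This bounds the terms with $n>n_0$ by descending induction, and those with $n<n_0$ by ascending induction. Finally,
\[ \len(C^{n_0})\le\len(C^{n_0-1})+c+\len(C^{n_0+1}).\qedhere \]
\end{proof}

\section{Background on reductive groups and their varieties}\label{s:back}

Varieties are reduced and quasi-projective over $\overline{\F}_{q_0}$, where $q_0\ne p$. When a finite group $\Gamma$ acts on a variety $X$, we write $\cR(X)\in D^b(k\Gamma)$ for the complex of compactly supported \'etale cohomology with coefficients in $k$. If the action is free, then $\cR(X)$ is perfect and $\cR(X/\Gamma)\cong\cR(X)\Lo_{k\Gamma}k$. We use this together with the K\"unneth formula.

\begin{Thm}[{\cite[Theorems 3.2 and 4.2]{Ri}}]\label{t:Rickard}
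There is a complex $\widetilde{\cR}(X)$ which represents $\cR(X)$, and whose terms are summands of finite sums of the permutation modules $k[\Gamma/\Gamma_x]$ for $x\in X$. For each $p$-subgroup $P$, the complexes $\widetilde{\cR}(X)(P)$ and $\widetilde{\cR}(X^P)$ of $kN_\Gamma(P)$-modules are homotopy equivalent.
\end{Thm}

The following notation is in force for the rest of this section and in Section \ref{s:proj}.

\begin{Hyp}\label{h:conn}
Let $\bG$ be a connected reductive group over $\overline{\F}_{q_0}$ with a Steinberg endomorphism $F$. Set $G=\bG^F$, $b=b_0(G)$, and $\cL(g)=g^{-1}F(g)$. A quantity is \emph{bounded} if it is bounded by a function of $\dim\bG$ and $|G|_p$.

Fix an $F$-stable Borel subgroup $\bB$ and an $F$-stable maximal torus in it, with Weyl group $W$. For $w\in W$ and for each parabolic subgroup $\bP$, set
\[ X_w=\{g\bB\mid\cL(g)\in\bB w\bB\},\qquad X_{\bP}=\{g\bP\mid\cL(g)\in\bP F(\bP)\}. \]
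For a subvariety $Z\subseteq\bG$, set $Y(Z)=\cL^{-1}(Z)$. The group $G$ acts freely on $Y(Z)$ from the left.
\end{Hyp}

There are only finitely many root data of bounded dimension. So by the constructibility of higher direct images with compact support over $\operatorname{Spec}\Z[1/p]$, the total mod $p$ Betti numbers of $\bG$, $\bB$, the flag varieties, and the varieties
\begin{equation}\label{e:cells}
\bB v\bB\cap\dot x\,\bB w\bB\,\dot y^{-1}\qquad(v,w,x,y\in W)
\end{equation}
are bounded, independently of $q_0$. Here $\dot x$ denotes a representative of $x$.

\begin{Defi}\label{d:triple}
A \emph{Levi triple} $(\bL,\bM,\bU)$ in $\bG$ consists of the unipotent radical $\bU$ of a parabolic subgroup, an $F$-stable Levi complement $\bL$ to $\bU$, and a closed connected $F$-stable subgroup $\bM$ with $[\bL,\bL]\le\bM\le\bL$. It is a \emph{Borel triple} if $\bL$ is a torus and $\bM=1$. In that case we set
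\[ d(\bU)=\dim\bU-\dim(\bU\cap F(\bU)),\qquad n(\bU)=2\dim\bU-d(\bU). \]
The \emph{level} of a nonzero semisimple $kG$-module $V$ is the least value of $d(\bU)$, over all Borel triples, for which $\mathrm{RHom}_{kG}(\cR(Y(\bU)),V)\ne0$.
\end{Defi}

For a Levi triple, $\bL^F$ acts freely on $Y(\bU)$ from the right. Up to a fibration in affine spaces, $Y(\bU)$ is the usual Deligne--Lusztig variety, and $Y(\bU)/\bL^F$ is $X_{\bP}$ for $\bP=F^{-1}(\bL\bU)$. For a Borel triple, this $X_{\bP}$ is some $X_w$ where $w$ has length $d(\bU)$, and the affine fibres have dimension $\dim\bU-d(\bU)$. In this notation, the results of Bonnaf\'e and Rouquier which we need are the following.

\begin{Thm}\label{t:BR}
\begin{enuma}
\item \textup{\cite[Theorem A and \S\,8]{BR}} Every simple $kG$-module has a level. If $(\bT,1,\bU)$ is a Borel triple and $V$ has level at least $d(\bU)$, then $\Hom(\cR(Y(\bU)),V[-n])=0$ for all $n\ne n(\bU)$.
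\item \textup{\cite[Th\'eor\`emes 9.3 and 11.4]{BR}} If $(\bL,\bM,\bU)$ is a Levi triple and $V$ is a simple $k\bL^F$-module which lies in no unipotent block, then $b\,\cR(Y(\bU))\Lo_{k\bL^F}V=0$.
\end{enuma}
\end{Thm}

We finish the section with two general lemmas.

\begin{Lem}\label{l:fixed}
Let a finite $p$-group $P$ act on a connected reductive group $\bM$ by algebraic automorphisms. Then $(\bM^P)^\circ$ is reductive, and $\bM^P/(\bM^P)^\circ$ is a $p$-group whose order is bounded in terms of $\dim\bM$ and $|P|$.
\end{Lem}

\begin{proof}
By induction, applied to the action of $P/Z$ on $(\bM^Z)^\circ$ for a central subgroup $Z$ of order $p$, we can assume that $|P|=p$. The action lifts to the cover $\bM_{\rm sc}\times Z(\bM)^\circ$ of $\bM$, whose kernel $K$ is central of order bounded in terms of $\dim\bM$. The image of the fixed subgroup of this cover is normal in $\bM^P$, and the quotient embeds in the $p$-group $H^1(P;K)$. The group $(\bM_{\rm sc})^P$ is connected and reductive by \cite[Theorem 8.2]{St}. The component group of $(Z(\bM)^\circ)^P$ has rank at most $\dim\bM$. It is killed by $p$, because the norm map sends $Z(\bM)^\circ$ into the identity component of the fixed subgroup.
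\end{proof}

\begin{Lem}\label{l:descent}
Let $(\bK_1,\bK_2)$ be $(1,\bB)$, or $(\bB,\bP)$ for a parabolic subgroup $\bP\ge\bB$. Let $X\subseteq\bG/\bK_2$ be a $G$-stable subvariety, with inverse image $\widehat X$ in $\bG/\bK_1$. Let $h^*$ be a cohomological functor on $D^b(kG)$ whose values have finite length, and such that $h^n(\cR(X))=0$ for all $n$ above some bounded number. If $\len h^n(\cR(\widehat X))$ is bounded for each $n$, then so is $\len h^n(\cR(X))$.
\end{Lem}

\begin{proof}
The higher direct images with compact support for $\bG/\bK_1\to\bG/\bK_2$ are $\bG$-equivariant sheaves. They are constant, with trivial equivariant structure, since $\bK_2$ is connected. Let $\beta_j$ be their ranks. These are bounded, and $\beta_t=1$ in the top degree $t=2\dim(\bK_2/\bK_1)$.

So there is a triangle $C\to\cR(\widehat X)\to\cR(X)[-t]\to C[1]$, where $C$ is an iterated extension of the $\cR(X)^{\beta_j}[-j]$ for $j<t$. Hence
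\[ \len h^n(\cR(X))\le\len h^{n+t}(\cR(\widehat X))+\sum_{j<t}\beta_j\len h^{n+t+1-j}(\cR(X)). \]
The degrees in the sum are all larger than $n$, so the lemma follows by descending induction.
\end{proof}

\section{Projective modules}\label{s:proj}

We keep Hypotheses \ref{h:conn}. Left modules are regarded as right modules via inversion when forming tensor products.

\begin{Lem}\label{l:built}
Let $(\bL,\bM,\bU)$ be a Levi triple, and set $\bP=F^{-1}(\bL\bU)$. Then $b\,\cR(Y(\bM\bU))$ is an iterated extension of a bounded number of complexes $b\,\cR(X_{\bP})[-j]$, with $|j|$ bounded.
\end{Lem}

\begin{proof}
By Lang's theorem for $\bM$, multiplication identifies $Y(\bM\bU)$ with $Y(\bU)\times_{\bM^F}\bM$. The group $\bM^F$ acts trivially on $H^*_c(\bM)$, whose dimension is bounded. So $\cR(Y(\bM\bU))$ is an iterated extension of boundedly many shifts of
\[ \cR(Y(\bU))\Lo_{k\bL^F}k[\bL^F/\bM^F]. \]
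Now $\bL^F/\bM^F=(\bL/\bM)^F$ is abelian. The composition factors of its group algebra are linear characters, each occurring $|\bL^F/\bM^F|_p\le|G|_p$ times. A nontrivial such character corresponds to a nontrivial central $p'$-element of the dual group of $\bL$. It thus lies in no unipotent block, and by Theorem \ref{t:BR}(b) it contributes nothing after multiplication by $b$. The trivial character contributes a shift of $\cR(X_{\bP})$.
\end{proof}

The stratification in the next proof is the one used for the orthogonality relations in \cite[\S\,6]{DL}. We need it for total Betti numbers rather than for Euler characteristics.

\begin{Lem}\label{l:Mackey}
For each $n$ and all $v,w\in W$, the dimension of $H^n\bigl(\cR(X_v)\Lo_{kG}\cR(X_w)\bigr)$ is bounded.
\end{Lem}

\begin{proof}
Set $Z_w=Y(\bB w\bB)$, the inverse image of $X_w$ in $\bG$. By Lemma \ref{l:descent}, applied to each variable in turn, it suffices to bound the cohomology of
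\[ \cR(Z_v)\Lo_{kG}\cR(Z_w)\cong\cR\bigl((Z_v\times Z_w)/G\bigr). \]
The map $(g,g')\mapsto(\cL(g),g^{-1}g')$ identifies $(Z_v\times Z_w)/G$ with
\[ \bigl\{(z,y)\in\bB v\bB\times\bG \,\big|\, y^{-1}zF(y)\in\bB w\bB\bigr\}. \]

Stratify this variety by the Bruhat cell $\bB x\bB$ which contains $y$. On such a stratum we can write $y=\beta\dot xu$ uniquely, where $\beta\in\bB$ and $u$ lies in a unipotent subgroup $\bU_x\le\bB$. Set $z'=\beta^{-1}zF(\beta)$. The two conditions become $z'\in\bB v\bB$ and $\dot x^{-1}z'F(\dot x)\in\bB w\bB$. Thus the stratum is isomorphic to
\[ \bB\times\bU_x\times\bigl(\bB v\bB\cap\dot x\,\bB w\bB\,F(\dot x)^{-1}\bigr). \]
The last factor has the form \eqref{e:cells}, so the Betti numbers are bounded.
\end{proof}

\begin{Prop}\label{p:Cartan}
The indecomposable projective modules in the principal block of $G$ have bounded length. So do the modules $b\,H^*_c(X_w;k)$ for $w\in W$.
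\end{Prop}

\begin{proof}
For complexes $C$ and $C'$, one of which is perfect, set
\[ \gen{C,C'}=\sum_n\dim H^n(C\Lo_{kG}C'). \]
This is symmetric, and is subadditive on triangles in each variable. Also, $\gen{\Pi_V^*,C}=[H^*(C):V]$. By \cite{BF}, the block has a bounded number of simple modules.

For each Borel triple, let $D_{\bU}$ be the minimal complex of projective modules which represents $b\,\cR(Y(\bU))$. It lies in degrees between $0$ and $2\dim\bU$. By Lemmas \ref{l:built} and \ref{l:Mackey},
\begin{equation}\label{e:DX}
\gen{D_{\bU},\cR(X_w)}\quad\text{is bounded for all $\bU$ and $w$.}
\end{equation}

Let $\cP_d$ be the set of modules $\Pi_V$ in the block for which $V$ has level at most $d$. Thus $\cP_{-1}$ is empty, and $\cP_{\dim\bG}$ contains all of them.

Each $\cP_d$ is closed under duality. Indeed, if $V$ has level $d$, then for some $\bU$ with $d(\bU)=d$, the module $\Pi_V$ occurs in exactly one degree of $D_{\bU}$, by Theorem \ref{t:BR}(a). It therefore has nonzero coefficient in the class of $\cR(Y(\bU))$ in the Grothendieck group of projective modules. This class is self-dual, since Lefschetz numbers are integers. So $\Pi_V^*$ also occurs in $D_{\bU}$.

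We prove by induction on $d$ that
\begin{equation}\label{e:ind}
\gen{\Pi,\cR(X_w)}\ \text{ and }\ \gen{\Pi,\Pi'}\ \text{ are bounded for all $\Pi,\Pi'\in\cP_d$ and $w\in W$.}
\end{equation}
This implies the proposition. Note that by Lemma \ref{l:built}, the first of these bounds implies one for $\gen{\Pi,D_{\bU}}$, for every Borel triple.

Assume \eqref{e:ind} for $d-1$. Let $\bU$ be such that $d(\bU)=d$, and set $D=D_{\bU}$ and $n_0=n(\bU)$. By Theorem \ref{t:BR}(a), the terms $D^n$ for $n\ne n_0$ are sums of members of $\cP_{d-1}$. By Lemma \ref{l:minimal}(a), the multiplicity of $\Pi_V\in\cP_{d-1}$ in $D^n$ is at most
\[ \gen{\Pi_V^*,D}+\gen{\Pi_V^*,D^{n\pm1}}, \]
and $\Pi_V^*\in\cP_{d-1}$. Using descending induction for $n>n_0$ and ascending induction for $n<n_0$, we see that each $D^n$ with $n\ne n_0$ has boundedly many indecomposable summands.

For every complex $C$, we have
\[ \gen{D^{n_0},C}\le\gen{D,C}+\sum_{n\ne n_0}\gen{D^n,C}. \]
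Each $\Pi\in\cP_d\smallsetminus\cP_{d-1}$ is a summand of $D^{n_0}$ for some such $\bU$. We apply the inequality three times.
\begin{itemize}
\item With $C=\cR(X_w)$, and using \eqref{e:DX}, we get the first bound in \eqref{e:ind} for $\cP_d$.
\item With $C\in\cP_{d-1}$, we get a bound for $\gen{\Pi,\Pi'}$ when $\Pi\in\cP_d$ and $\Pi'\in\cP_{d-1}$.
\item With $C\in\cP_d$, all terms on the right are now known to be bounded, and we get the second bound in \eqref{e:ind}.\qedhere
\end{itemize}
\end{proof}

\begin{Prop}\label{p:cohom}
For each Levi triple, the $kG$-module $b\,H^*_c(Y(\bM\bU);k)$ has bounded length.
\end{Prop}

\begin{proof}
By Lemma \ref{l:built}, it suffices to bound $b\,H^*_c(X_{\bP};k)$. Write $\bP=x\bP_1x^{-1}$ where $\bP_1\ge\bB$. Then $X_{\bP}$ is isomorphic to the subvariety of $\bG/\bP_1$ defined by the condition $\cL(g)\in\bP_1\cL(x)F(\bP_1)$. Its inverse image in $\bG/\bB$ is a union of varieties $X_w$. So the result follows from Proposition \ref{p:Cartan} and Lemma \ref{l:descent}.
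\end{proof}

\section{Modules with arbitrary vertex}\label{s:vertex}

The induction in this section passes through the groups $N_\Gamma(P)/P$. For this reason we allow a normal $p$-subgroup which acts trivially.

\begin{Hyp}\label{h:disc}
Let $\bH$, $\bG$, and $F$ be as in Theorem \ref{ThC}. Set $\Gamma=\bH^F$, $G=\bG^F$, and $b=b_0(G)$, and assume that $\bH=\Gamma\bG$. Let $P_0\le\Gamma$ be a $p$-subgroup which is normal in $\bH$, and set $\bar\Gamma=\Gamma/P_0$.

A $k\bar\Gamma$-module is \emph{principal} if $b$ acts on it as the identity. A quantity is \emph{bounded} if it is bounded by a function of $\dim\bG$, $|\bH/\bG|$, and $|\Gamma|_p$. For each $p$-subgroup $P$ with $P_0\le P\le\Gamma$, set
\[ \bC_P=C_{\bG}(P)^\circ,\qquad C_P=\bC_P^F,\qquad \bH_P=N_\Gamma(P)\bC_P. \]
\end{Hyp}

Note that $\bC_{P_0}=\bG$. For a $k\bar\Gamma$-module $M$, we write $M(P)$ in place of $M(P/P_0)$.

\begin{Lem}\label{l:local}
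The triple $(\bH_P,F,P)$ satisfies Hypotheses \ref{h:disc}, with $\bH_P^\circ=\bC_P$ and $\bH_P^F=N_\Gamma(P)$, and $|\bH_P/\bC_P|$ is bounded. Also, $\Br_P(b)=b_0(C_P)$. Hence if $M$ is a principal $p$-permutation module, so is $M(P)$.
\end{Lem}

\begin{proof}
By Lemma \ref{l:fixed}, $\bC_P$ is reductive and $C_G(P)/C_P$ is a $p$-group. Since $|N_\Gamma(P):C_G(P)|\le|\Aut(P)|\cdot|\Gamma/G|$, the first statement follows.

The principal block idempotent does not change on passing to a normal subgroup of $p$-power index. So $b=b_0(GP)$. By Brauer's third main theorem, $\Br_P(b)=b_0(C_{GP}(P))=b_0(C_P)$.
\end{proof}

We now construct the varieties described in the introduction. Fix a $p$-subgroup $Q$ with $P_0\le Q\le\Gamma$, and a Borel triple $(\bT,1,\bU_Q)$ in $\bC_Q$.

Choose a cocharacter $\lambda$ of $\bT$ in the chamber defined by $\bU_Q$, and sufficiently general that $C_{\bG}(\lambda)=C_{\bG}(\bT)$. Let $\bL\bU$ be the parabolic subgroup of $\bG$ defined by $\lambda$, where $\bL=C_{\bG}(\bT)$ and $\bU$ is the unipotent radical. Set
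\[ \bM=[\bL,\bL]\cdot[Z(\bL)^\circ,Q]. \]
Then $(\bL,\bM,\bU)$ is a Levi triple in $\bG$, and each of its members is normalized by $Q$.

The group $\bM^Q$ is finite. To see this, note that $(\bL^Q)^\circ=C_{\bC_Q}(\bT)=\bT\le Z(\bL)^\circ$. The identity component of $\bM\cap Z(\bL)^\circ$ is the torus $[Z(\bL)^\circ,Q]$, and this has only finitely many $Q$-fixed points.

Define
\begin{equation}\label{e:Y}
\widetilde Y=\{h\in\bH\mid h^{-1}F(h)\in\bM\bU\}\qquad\text{and}\qquad Y=\widetilde Y/Q,
\end{equation}
where $Q$ acts by right multiplication. The group $\Gamma$ acts by left multiplication, and $P_0$ acts trivially on $Y$. The stabilizers in $\bar\Gamma$ of points of $Y$ are $p$-groups of order at most $|Q/P_0|$. For each $p$-subgroup $P$ with $P_0\le P\le\Gamma$, we have
\[ Y^P=Y_P/Q\qquad\text{where}\qquad Y_P=\{h\in\widetilde Y\mid h^{-1}Ph\le Q\}. \]

\begin{Lem}\label{l:pieces}
The variety $Y_P$ is the disjoint union of a bounded number of open and closed subvarieties $\Omega$, with the following properties.
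\begin{enuma}
\item They are permuted by $N_\Gamma(P)$, and the stabilizer of each is $C_P$.
\item As a $C_P$-variety, each is isomorphic to $Y(\bM'\bU')$ for some Levi triple $(\bL',\bM',\bU')$ in $\bC_P$.
\item If $|P|=|Q|$, then these are Borel triples, with $d(\bU')=d(\bU_Q)$ and $n(\bU')=n(\bU_Q)$.
\item If $P=Q$, then one of them is the variety $Y(\bU_Q)$ for $\bC_Q$.
\end{enuma}
\end{Lem}

\begin{proof}
The set of all $h\in\bH$ with $h^{-1}Ph\le Q$ is a union of at most $|\Hom(P,Q)|\cdot|C_{\bH}(P):\bC_P|$ cosets $\bC_Ph$. This number is bounded by Lemma \ref{l:fixed}. Fix one such coset, and set $P_1=h^{-1}Ph\le Q$, which does not depend on the choice of $h$ in it.

Since $F$ fixes $P$ and $P_1$ elementwise, $h$ and $F(h)$ induce the same isomorphism between them. So $\cL(h)$ centralizes $P_1$. If $h\in\widetilde Y$, it follows that $\cL(h)\in\bM^{P_1}\bU^{P_1}$. Set
\[ \bL_1=(\bL^{P_1})^\circ,\qquad\bM_1=(\bM^{P_1})^\circ,\qquad\bU_1=\bU^{P_1}. \]
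The cocharacter $\lambda$ takes values in $\bC_{P_1}$, and contracts $\bU_1$ to the identity. So $\bU_1$ is connected, and $\bL_1\bU_1$ is the parabolic subgroup of $\bC_{P_1}$ defined by $\lambda$. Since $[\bL_1,\bL_1]$ is a connected subgroup of $\bM^{P_1}$, $(\bL_1,\bM_1,\bU_1)$ is a Levi triple in $\bC_{P_1}$.

Let the $\Omega$ be the nonempty sets of the form
\[ \Omega=\{h'\in\bC_Ph\mid\cL(h')\in a\bM_1\bU_1\},\qquad a\in\bM^{P_1}. \]
They are open and closed in $Y_P$, and their number is bounded by Lemma \ref{l:fixed} for $\bM$. Left multiplication by an element of $N_\Gamma(P)$ does not change $\cL(h')$, and it preserves the coset $\bC_Ph$ only if that element lies in $\bC_P$. This proves (a).

Fix $\Omega$. Apply Lang's theorem to the endomorphism $c\mapsto aF(c)a^{-1}$ of $\bC_{P_1}$. It shows that after multiplying a point of $\Omega$ on the right by an element of $\bC_{P_1}$, we obtain $h_0\in\bC_Ph$ with $\cL(h_0)=a$. For $c\in\bC_P$, we then have
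\[ \cL(ch_0)=h_0^{-1}\cL(c)h_0\,a. \]
The element $a$ normalizes $\bL_1$, $\bM_1$, $\bU_1$, and $F(\bU_1)$. Let $(\bL',\bM',\bU')$ be the conjugate of $(\bL_1,\bM_1,\bU_1)$ by $h_0$. Then $ch_0\in\Omega$ if and only if $\cL(c)\in\bM'\bU'$. Since $F(h_0)=h_0a$, the groups $\bL'$ and $\bM'$ are $F$-stable, and $F(\bU')=h_0F(\bU_1)h_0^{-1}$. This proves (b).

If $|P|=|Q|$, then $P_1=Q$ and $(\bL_1,\bM_1,\bU_1)=(\bT,1,\bU_Q)$. So (c) follows from the formula for $F(\bU')$. For (d), take $h=a=1$.
\end{proof}

\begin{Defi}
A complex $C$ of principal $p$-permutation $k\bar\Gamma$-modules is \emph{$c$-controlled} if for each $p$-subgroup $P$ with $P_0\le P\le\Gamma$, the modules $H^n(C(P))$ vanish for $|n|>c$, and have length at most $c$ over $C_P$ for all $n$.

If $M$ is an indecomposable principal $p$-permutation module with vertex $P/P_0$, write $M(P)=\Pi_V$ for a simple $k[N_\Gamma(P)/P]$-module $V$. The \emph{level} of $M$ is the level of the semisimple $kC_P$-module obtained by restricting $V$.
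\end{Defi}

If $C$ is $c$-controlled, then by (B1), so is the minimal model of $C(P)$, with respect to $(\bH_P,F,P)$.

\begin{Prop}\label{p:complex}
Let $M$ be an indecomposable principal $p$-permutation $k\bar\Gamma$-module, of level $d$ and with vertex of order $p^m$. Then there are a minimal complex $C$ of principal $p$-permutation modules, a bounded number $c$, and an integer $n_0$ with $|n_0|\le c$, such that
\begin{enuma}
\item $C$ is $c$-controlled, and its indecomposable summands have vertices of order at most $p^m$;
\item $M$ is a summand of $C^{n_0}$; and
\item for $n\ne n_0$, each indecomposable summand of $C^n$ with vertex of order $p^m$ has level less than $d$.
\end{enuma}
\end{Prop}

\begin{proof}
Let $Q/P_0$ be a vertex of $M$, and write $M(Q)=\Pi_{V_0}$. Choose a Borel triple $(\bT,1,\bU_Q)$ in $\bC_Q$ such that $d(\bU_Q)=d$ and
\[ \mathrm{RHom}_{kC_Q}(\cR(Y(\bU_Q)),V_0)\ne0. \]
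Define $Y$ as in \eqref{e:Y}. Let $C$ be the minimal model of $b\,\widetilde{\cR}(Y)$, and set $n_0=n(\bU_Q)$.

\smallskip\noindent\textbf{(a)} The statement about vertices holds by Theorem \ref{t:Rickard}. By the same theorem and Lemma \ref{l:local}, $C(P)$ represents
\[ b_0(C_P)\,\cR(Y^P)\cong b_0(C_P)\,\cR(Y_P)\Lo_{kQ}k. \]
Its cohomology lies in degrees between $0$ and $2\dim\bG$. By Lemma \ref{l:pieces}(b) and Proposition \ref{p:cohom}, $b_0(C_P)H^*_c(Y_P;k)$ has bounded length over $C_P$. Using the bar resolution of $k$ over $kQ$, we conclude that each $H^n(C(P))$ has bounded length.

\smallskip\noindent\textbf{(b,c)} Let $P$ be such that $|P|=|Q|$, and set $N=N_\Gamma(P)$. Then $C(P)$ is a complex of projective $k[N/P]$-modules. For $h\in Y_P$ we have $Ph=hQ$, so $Y^P=P\backslash Y_P$. Also, $N$ acts freely on $Y_P$. So by Lemma \ref{l:pieces}(a), for each principal simple $k[N/P]$-module $V$,
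\begin{align*}
\mathrm{RHom}_{k[N/P]}(C(P),V)&\cong\mathrm{RHom}_{kN}(\cR(Y_P),V)\\
&\cong\bigoplus_\Omega\mathrm{RHom}_{kC_P}(\cR(\Omega),V),
\end{align*}
where $\Omega$ runs over representatives for the $N$-orbits of pieces.

We now apply Lemma \ref{l:pieces}(c) and Theorem \ref{t:BR}(a). If $V$ has level at least $d$, then $\Pi_V$ can occur in the minimal model of $C(P)$ only in degree $n_0$. By Lemma \ref{l:pieces}(d), $\Pi_{V_0}$ does occur when $P=Q$. So (b) and (c) follow from Lemma \ref{l:count}.
\end{proof}

\begin{Prop}\label{p:main}
Under Hypotheses \ref{h:disc}, the indecomposable principal $p$-permutation $k\bar\Gamma$-modules have bounded length.
\end{Prop}

\begin{proof}
We prove two statements by induction on $m$, simultaneously for all triples $(\bH,F,P_0)$.
\begin{itemize}[leftmargin=14mm,itemsep=4pt]
\item[$(S_m)$] Each indecomposable principal $p$-permutation module with vertex of order at most $p^m$ has bounded length.
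\item[$(T_m)$] Let $C$ be a $c$-controlled minimal complex whose indecomposable summands have vertices of order at most $p^m$. Then the length of $\bigoplus_nC^n$, and the degrees in which $C$ is nonzero, are bounded by numbers which may also depend on $c$.
\end{itemize}
Since $p^m\le|\Gamma|_p$ in all cases of interest, the proposition follows.

An indecomposable principal projective $k\bar\Gamma$-module is a quotient of $\Ind_G^\Gamma\Pi$ for some indecomposable projective $\Pi$ in the principal block of $G$. So $(S_0)$ follows from Proposition \ref{p:Cartan}, and then $(T_0)$ follows from Lemma \ref{l:minimal}(b). Now let $m\ge1$, and assume $(S_{m-1})$ and $(T_{m-1})$.

\smallskip\noindent\textbf{Step 1:} Let $C$ be as in $(T_m)$. We claim that it has a bounded number of nonprojective indecomposable summands, and that they lie in bounded degrees.

For each $p$-subgroup $P>P_0$, the minimal model of $C(P)$ is $c$-controlled with respect to $(\bH_P,F,P)$. By (B1) and (B2), its summands have vertices of order at most $p^{m-1}$ in $N_\Gamma(P)/P$. By Lemma \ref{l:local} and $(T_{m-1})$, it has bounded length and lies in bounded degrees. So by Lemma \ref{l:count}, the summands of $C$ with vertex $P/P_0$ are bounded in number and lie in bounded degrees. There are boundedly many conjugacy classes of such $P$, and the claim follows.

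\smallskip\noindent\textbf{Step 2:} We prove $(S_m)$ for modules $M$ with vertex of order $p^m$, by induction on the level $d\le\dim\bG$ of $M$. Let $C$ and $n_0$ be as in Proposition \ref{p:complex}.

In each degree $n\ne n_0$, every indecomposable summand of $C^n$ has either a vertex of order less than $p^m$, or a vertex of order $p^m$ and level less than $d$. It thus has bounded length, by $(S_{m-1})$ or by the induction on $d$. By Step 1, the nonprojective part of $C^n$ has bounded length for $n\ne n_0$. The indecomposable projective summands have bounded length by $(S_0)$, and the cohomology of $C$ has bounded length since $C$ is $c$-controlled. So by Lemma \ref{l:minimal}(b), $C^{n_0}$ has bounded length, and hence so does its summand $M$.

\smallskip\noindent\textbf{Step 3:} Statement $(T_m)$ now follows from Step 1, $(S_m)$, and Lemma \ref{l:minimal}(b).
\end{proof}

\section{Reduction to groups of Lie type}\label{s:red}

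Throughout this section, $S$ is a finite $p$-group, and \emph{bounded} means bounded in terms of $|S|$.

Field automorphisms are not algebraic automorphisms, so Theorem \ref{ThC} does not apply to them directly. We deal with this by the familiar method of restriction of scalars (compare \cite{Di}).

\begin{Lem}\label{l:scalars}
Let $K=\bK^\sigma$ be a quasisimple group of Lie type, where $\bK$ is simple and simply connected. Assume that $S$ acts on a direct product $E$ of copies of $K$, and permutes the factors transitively. Then there is a connected reductive group $\bG$ with $\dim\bG\le|S|\cdot\dim\bK$, a Steinberg endomorphism $F$ of $\bG$, and an action of $S$ on $\bG$ by algebraic automorphisms commuting with $F$, such that $\bG^F\cong E$ as groups with $S$-action.
\end{Lem}

\begin{proof}
Take $\sigma$ in standard form. Let $\psi$ be the standard Frobenius endomorphism over the prime field, or the special isogeny whose square it is when $\bK$ has such an isogeny. Let $\mathfrak{A}$ be the group of abstract automorphisms of $\bK$ generated by $\psi$, and by those inner and graph automorphisms which commute with $\sigma$.

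Then $\sigma$ is central in $\mathfrak{A}$. By Steinberg's description of $\Aut(K)$, restriction induces an isomorphism $\mathfrak{A}/\gen\sigma\cong\Aut(K)$ (see \cite[\S\,2.5]{GLS} or \cite[Theorem 3.4]{BMO2}). There is a homomorphism $\deg\colon\mathfrak{A}\to\Z$ with $\deg(\psi)=1$, such that the elements of positive degree are morphisms of varieties and those of degree zero are algebraic automorphisms.

Let $S_1\le S$ be the stabilizer of one factor $K$, and set
\[ \widehat S=\{(s,\alpha)\in S_1\times\mathfrak{A}\mid \text{$s$ and $\alpha$ induce the same automorphism of $K$}\}. \]
This is an extension of $S_1$ by $\gen\sigma$. Let $e>0$ generate the group of degrees of its elements. Then $\iota(s,\alpha)=(s,\deg(\alpha)/e)$ defines an embedding $\iota\colon\widehat S\to S\times\Z$. Set
\[ \bG=\bigl\{\phi\colon S\times\Z\to\bK\,\big|\,\phi(\iota(s,\alpha)x)=\alpha(\phi(x))\text{ for all $(s,\alpha)\in\widehat S$ and all $x$}\bigr\}. \]
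The group $S\times\Z$ acts on $\bG$ by right translation.

Each coset $\iota(\widehat S)x$ meets $S\times\{0\}$. So restriction identifies $\bG$ with the group of functions $S\to\bK$ which are equivariant for the elements of $\widehat S$ of degree zero. This makes $\bG$ an algebraic group, isomorphic to a product of at most $|S|$ copies of $\bK$, on which $S$ acts algebraically.

Let $F$ be the action of $1\in\Z$. If $(t,\tau)\in\widehat S$ has degree $e$, then $(F\phi)(s)=\tau(\phi(t^{-1}s))$, so $F$ is a morphism. Its $(\deg(\sigma)/e)$-th power acts as $\sigma$ on each factor, so $F$ is a Steinberg endomorphism. Finally, $\bG^F$ is the group of $S_1$-equivariant functions $S\to K$, which is $E$.
\end{proof}

When $S$ acts on a finite group $E$, let $\mu(E,S)$ be the least length of $kEj$, over all idempotents $j\in(kE)^S$ of augmentation $1$. Taking tensor products and images of idempotents shows that
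\begin{equation}\label{e:mu}
\mu(E_1\times E_2,S)\le\mu(E_1,S)\,\mu(E_2,S)\quad\text{and}\quad\mu(E/N,S)\le\mu(E,S),
\end{equation}
where $N\nsg E$ is $S$-invariant.

\begin{Prop}\label{p:layer}
Let $E$ be a central product of quasisimple groups, each of order divisible by $p$. Assume that $S$ acts on $E$, and that $|E|_p\le|S|$. Then $\mu(E,S)$ is bounded.
\end{Prop}

\begin{proof}
Each factor has a simple quotient of order divisible by $p$, so the number of factors is bounded. The action of $S$ lifts to the universal central extension of $E$, which is a direct product of quasisimple groups. Its Sylow $p$-subgroups have bounded order, since the $p$-part of a Schur multiplier embeds in the multiplier of a Sylow $p$-subgroup. So by \eqref{e:mu}, it suffices to consider a direct product $E$ of copies of a universal covering group $K$, where $S$ permutes the copies transitively and $|E|_p$ is bounded.

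We now use the classification of finite simple groups. Only finitely many alternating groups, and only finitely many groups of Lie type in characteristic $p$, have Sylow $p$-subgroups of bounded order. The rank of a group of Lie type with such Sylow subgroups is bounded, as one sees from its Weyl group. Only finitely many groups of Lie type have exceptional multipliers. So either $|K|$ is bounded, in which case we take $j=1$, or else $K=\bK^\sigma$ for a simply connected simple group $\bK$ of bounded dimension in characteristic $q_0\ne p$.

In the second case, let $\bG$ and $F$ be as in Lemma \ref{l:scalars}. Set $\bH=\bG\rtimes S$, and extend $F$ by the identity on $S$. Then $\bH^F=E\rtimes S$. Let $E$ act on $kE$ by left multiplication, and let $S$ act through its action on $E$. This makes $kE$ a permutation module for $E\rtimes S$, whose endomorphisms are the right multiplications by elements of $(kE)^S$.

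Let $j\in(kE)^S$ be a primitive idempotent of augmentation $1$. Then $kEj$ is an indecomposable $p$-permutation module for $\bH^F$, and $jb_0(E)=j$. So $kEj$ has bounded length by Theorem \ref{ThC}.
\end{proof}

It remains to deal with outer automorphisms of order prime to $p$, of which there can be unboundedly many. For this we use the theorem of Alperin \cite{Al} and Dade \cite{Da}. It says that if $N_0\nsg N$ has index prime to $p$, and $N=N_0C_N(T)$ for $T\in\Syl_p(N_0)$, then multiplication by $b_0(N)$ is an isomorphism from $kN_0b_0(N_0)$ onto $kNb_0(N)$.

\begin{Prop}\label{p:all}
Let $G$ be a finite group with $S\in\Syl_p(G)$, where $S$ acts on $G$ by conjugation. Then $\mu(G,S)$ is bounded.
\end{Prop}

\begin{proof}
The principal blocks of $G$ and $G/O_{p'}(G)$ are isomorphic as interior $S$-algebras. So we can assume that $O_{p'}(G)=1$. Let $E$ be the product of the components $K_1,\dots,K_t$ of $G$. Each $K_r/Z(K_r)$ has order divisible by $p$. Set
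\[ N_0=F^*(G)=O_p(G)E\qquad\text{and}\qquad T=S\cap N_0. \]
By the Frattini argument, $N_0C_G(T)$ is normal in $G$, of index at most $|\Aut(T)|$.

The group $C_G(T)$ centralizes $O_p(G)$ and normalizes each $K_r$. Since $C_G(N_0)\le N_0$, the kernel of $C_G(T)\to\prod_r\Out(K_r)$ lies in $N_0$. So $X=N_0C_G(T)/N_0$ is solvable, by the Schreier conjecture (a consequence of the classification). The solvable group $X/O_{p'}(X)$ has a normal $p$-subgroup of order at most $|S|$ which contains its own centralizer. Hence $X/O_{p'}(X)$ has bounded order.

Let $N$ be the inverse image of $O_{p'}(X)$ in $G$. Then $N\nsg G$ has bounded index, $N/N_0$ has order prime to $p$, and $N=N_0C_N(T)$. By the theorem of Alperin and Dade,
\[ kNb_0(N)=kN_0b_0(N). \]

By Proposition \ref{p:layer}, there is an idempotent $j_0\in(kE)^S$ of augmentation $1$ such that $kEj_0$ has bounded length. Since $|N_0/E|\le|S|$, the module $kN_0j_0$ also has bounded length. Set $j=j_0b_0(N)$, an idempotent in $(kG)^S$ of augmentation $1$. As a $kN_0$-module, $kNj=kN_0j_0b_0(N)$ is a quotient of $kN_0j_0$, so it has bounded length. Since $|G/N|$ is bounded, so does $kGj=\Ind_N^G(kNj)$.
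\end{proof}

\end{document}
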